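# On the chain-level classification of simply connected manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed oriented $d$-manifold. Its integral chain complex is an algebra over the prop of multilinear operations that are natural for open embeddings. We show that, up to homotopy, these operations are generated by the intersection pairing, the diagonal, the augmentation and cap products with characteristic classes. If $M$ is simply connected and $d\ge5$, we prove that the quasi-isomorphism type of this algebra determines $M$ up to homeomorphism, or up to PL homeomorphism in the PL category. For $d\geq 6$ the algebra also detects isotopy classes of homeomorphisms. Finally, for $d\geq 5$, a simply connected finite complex has the homotopy type of a closed $d$-manifold exactly when its chains underlie a nondegenerate algebra of this kind.

## 1 Introduction

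Let $M$ be an oriented $d$-manifold and let $C_*M$ be its integral chain complex. This complex has a diagonal, as the chains of any space do, and it also has an intersection pairing. For compact PL manifolds, McClure [Mc] showed that the pairing extends to a partially defined commutative algebra structure, and hence gives an $E_\infty$ algebra.

How much of $M$ do such chain-level structures record? Mandell [Ma] proved that the diagonal, with its higher homotopies, determines the homotopy type of a simply connected space of finite type. Sullivan [Su2, Postscript] asked for the corresponding result about manifolds: an algebraic model of a simply connected closed topological manifold, consisting of an integral chain complex with a hierarchy of homotopies that express commutativity, associativity and Poincaré duality.

We give such a model. Let CAT be Top, PL or Diff. By an *isomorphism* we mean an orientation-preserving homeomorphism, PL homeomorphism or diffeomorphism respectively. Let $P(k,l)$ be the complex of operations
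$$(C_*M)^{\otimes k}\to (C_*M)^{\otimes l}$$
that are natural, up to coherent homotopy, for open embeddings of oriented CAT $d$-manifolds. These complexes form a prop $P$, and each $C_*M$ is a $P$-algebra (Section 3). For topological manifolds, $P$ is quasi-isomorphic to an ordinary differential graded prop acting strictly on a model for the chains (Section 6).

**Theorem 1.1.** *Let $M$ and $N$ be closed simply connected oriented CAT $d$-manifolds. Assume $d\ge5$, or $d=4$ and CAT $=$ Top.*

(a) *For CAT $=$ Top or PL, the manifolds $M$ and $N$ are isomorphic if and only if $C_*M$ and $C_*N$ are quasi-isomorphic $P$-algebras. Moreover, each quasi-isomorphism induces the same map on cohomology as some isomorphism.*

(b) *For CAT $=$ Diff, if $C_*M$ and $C_*N$ are quasi-isomorphic $P$-algebras, then $N$ is isomorphic to $M\#\Sigma$ for a homotopy sphere $\Sigma$ that bounds a parallelizable manifold. In particular $M$ and $N$ are diffeomorphic if $d$ is even.*

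For this to be informative one must know what the operations are. They are determined by their behavior on disjoint unions of Euclidean spaces (Remark 5.4), and they have the following description, made precise in Theorem 5.2.

**Theorem 1.2.** *Up to homotopy, every natural chain map $(C_*M)^{\otimes k}\to (C_*M)^{\otimes l}$, of any degree, is uniquely a sum of composites of three maps: an iterated intersection pairing, a cap product with a characteristic class, and a map made from diagonals and augmentations.*

One might expect Theorem 1.1 to follow by recovering first the homotopy type and then the tangent bundle. That is not enough, because there are homotopy equivalent simply connected parallelizable manifolds that are not homeomorphic (Example 12.2). For framed manifolds the characteristic classes disappear from Theorem 1.2, and the algebra still determines the homeomorphism type (Corollary 12.1). The extra information lies in the higher homotopies relating the intersection pairing to the diagonal.

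The second goal of the paper is to treat maps.

**Theorem 1.3.** *Let CAT be Top or PL, and let $M$ and $N$ be closed, simply connected and oriented, of dimension $d\ge6$. Two isomorphisms $M\to N$ are isotopic if and only if they induce homotopic maps of $P$-algebras.*

The third goal is an existence theorem. Call a $P$-algebra with underlying complex $V$ *nondegenerate* if its intersection number $V\otimes V\to\mathbb Z[d]$ is adjoint to a quasi-isomorphism $V\to V^\vee[d]$. The dual $V^\vee$ is always an $E_\infty$ algebra, by means of the diagonal.

**Theorem 1.4.** *Let CAT be Top or PL and let $d\ge5$. A simply connected finite complex $X$ is homotopy equivalent to a closed CAT $d$-manifold if and only if $C^*X$ is quasi-isomorphic, as an $E_\infty$ algebra, to the dual of a nondegenerate $P$-algebra.*

Sullivan's problem does not specify the hierarchy of homotopies. These theorems solve it for the hierarchy of all natural operations, in the sense in which Mandell's theorem solves the problem for homotopy types. Two things are not done here. We do not present $P$ at the chain level by generators and relations, and we do not characterize the nondegenerate algebras that are of the form $C_*M$.

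Here is an outline. Section 2 compares the results with earlier work. Section 3 defines $P$. Section 4 constructs a natural map $c_M$ from $M\times M$ to a fixed space $E$, which refines the intersection number. Section 5 computes the homology of $P$, and Section 6 gives the strict model.

Section 7 shows that the $P$-algebra of $M$ determines the homotopy class of $c_M$. Section 8 deduces Theorems 1.1 and 1.3 from two geometric propositions, which are proved in Sections 9 and 10. Section 11 proves Theorem 1.4, and Section 12 treats parallelizable manifolds.

## 2 Earlier algebraic models of manifolds

The proofs do not depend on this section.

Sullivan [Su1, Section 13] showed that the rational minimal model, the Pontryagin classes and certain integral data determine a simply connected closed smooth manifold of dimension at least five up to finitely many possibilities. Mandell's invariant has no finite ambiguity, but it sees only the homotopy type. This remains true when evaluation on the fundamental class is added to the $E_\infty$ algebra $C^*M$.

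Structures combining the intersection pairing with the diagonal have been studied in characteristic zero; see Johnson-Freyd [JF] and Naef and Willwacher [NW]. The idea of controlling the higher homotopies by a locality condition appears in [JF]. Naturality for open embeddings plays that role here.

Ranicki's algebraic theory of surgery [Ra] describes the topological manifold structures on a simplicial complex in terms of local Poincaré duality. His chain complexes are parametrized by the simplices of that complex, so the space is part of the data. A $P$-algebra is a single chain complex with operations, and its quasi-isomorphisms need not respect any notion of support.

The closest geometric work is that of Krannich, Kupers and Mezher [KKM, Section 2]. Building on a construction of Naef and Safronov [NS], they recover Atiyah duality and the Pontryagin–Thom collapse of a closed manifold from the homotopy coherent diagram of its framed configuration spaces of at most two points. They use this to detect exotic spheres, and they point out the connection with normal invariants. Proposition 8.3 below is a version of their observation. We prove the form we need, in which the input is a single stable cohomotopy class. The new steps are that this class can be read off from one unstructured homotopy class of maps (Proposition 8.2), and that this homotopy class can be recovered from operations on ordinary integral chains (Proposition 7.3).

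## 3 Natural operations

Fix CAT and $d\geq 2$. Manifolds are second countable and oriented, and have no boundary unless we say otherwise. *Embedding* means orientation-preserving open CAT embedding, except in Section 10. Let $\mathcal M$ be the $\infty$-category of $d$-manifolds and spaces of embeddings. In the PL case these spaces are simplicial sets. Limits and colimits are always homotopy limits and colimits.

**Notation 3.1.** (i) Write $\bar k=\{1,\dots,k\}$. As in [Mc], a map $S\colon\bar l\to\bar j$ induces a map $S^*\colon M^j\to M^l$, whose $i$-th coordinate is $x_{S(i)}$.

(ii) $F_jM\subset M^j$ is the space of $j$-tuples of distinct points. The projections $M\times M\to M$ are $p_1$ and $p_2$.

(iii) $\mathcal D$ is the derived $\infty$-category of $\mathbb Z$. The $n$-fold suspension of $V$ is $V[n]$, and its derived dual is $V^\vee$.

The $\infty$-category $\mathcal F=\operatorname{Fun}(\mathcal M,\mathcal D)$ is stable, and it is symmetric monoidal under the objectwise tensor product. Write $\operatorname{Nat}$ for its mapping complexes. Let $C\in\mathcal F$ be the functor $M\mapsto C_*M$. By the Eilenberg–Zilber theorem, $C^{\otimes k}$ is the functor $M\mapsto C_*(M^k)$.

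**Definition 3.2.** (i) $P(k,l)=\operatorname{Nat}(C^{\otimes k},C^{\otimes l})$. Thus $H^nP(k,l)$ is the group of homotopy classes of maps $C^{\otimes k}\to C^{\otimes l}[n]$.

(ii) $\mathcal P$ is the smallest stable full subcategory of $\mathcal F$ containing $C^{\otimes k}$ for all $k\ge0$. It is closed under tensor products.

(iii) A *$P$-algebra* is an exact symmetric monoidal functor $A\colon\mathcal P\to\mathcal D$. Its *underlying complex* is $A(C)$. A *quasi-isomorphism* is a symmetric monoidal transformation that is an equivalence on $C$, and hence on every object. Write $\operatorname{Alg}$ for the space of $P$-algebras and quasi-isomorphisms.

So a $P$-algebra is a complex $V$ with maps $P(k,l)\to\operatorname{Hom}(V^{\otimes k},V^{\otimes l})$ that respect composition, tensor products and permutations up to coherent homotopy. The category $\mathcal P$ is a device for recording the coherence.

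Evaluation at $M$ is a $P$-algebra $A_M$ with underlying complex $C_*M$. This is the algebra meant in the introduction. It depends functorially on $M\in\mathcal M$. In particular, isomorphisms induce quasi-isomorphisms and isotopies induce homotopies.

## 4 The tangent bundle and the diagonal

*Bundle* will mean CAT microbundle. The tangent bundle $\tau_M$ has total space $M\times M$, projection $p_1$, and the diagonal as zero section. A family of embeddings $e$ induces a family of bundle maps $e\times e$. Hence the classifying maps
$$t\colon M\to B_d:=B\mathrm{SCAT}(d)$$
form a natural transformation from the functor $M\mapsto M$ to a constant functor.

Let $\Gamma$ be the monoid $\operatorname{Emb}(\mathbb R^d,\mathbb R^d)$. The following is standard; see [AF, Section 2] and [Lu, Section 5.4].

**Lemma 4.1.** *There is an equivalence $B\Gamma\simeq B_d$ and a natural equivalence*
$$\operatorname{Emb}(\bar j\times\mathbb R^d,M)_{h\Gamma^j}\simeq F_jM$$
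*under which the projection to $B\Gamma^j$ is the restriction of $t^j$.*

*Proof.* Passing to germs at the centers identifies $\operatorname{Emb}(\bar j\times\mathbb R^d,M)$, up to equivalence, with the space of configurations having an oriented frame at each point. It identifies $\Gamma$ with the structure group. In Top and PL this uses the theorems of Kister [Ki] and Kuiper–Lashof [KL]. Now divide by the structure group. ∎

Next we refine the cohomology class of the diagonal. A bundle $\xi$ over $Y$ determines a fibration of pointed spheres, whose fiber over $y$ is the homotopy cofiber of $\xi_y-0\to\xi_y$. Let $S^\xi$ be its fiberwise suspension spectrum and $Y^\xi$ the Thom spectrum. Both are defined for virtual bundles as well.

**Notation 4.2.** $\pi^\xi(Y,Y')$ is the group of homotopy classes of sections of $\Omega^\infty S^\xi$ that are trivialized over $Y'$. We omit pullbacks of $\xi$ from the notation. On a product or fiber product, the pullback is always along $p_1$.

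This is twisted stable cohomotopy. It satisfies excision and has products $\pi^\xi\otimes\pi^{\xi'}\to\pi^{\xi+\xi'}$. A bundle $\xi$ over $Y$ with total space $W$ has a *tautological class* in $\pi^\xi(W,W-Y)$, which sends a point of a fiber to its image in the sphere of that fiber. Tautological classes are preserved by bundle maps and are multiplicative for Whitney sums.

**Definition 4.3.** For a manifold $M$ of any dimension, let $\bar\delta_M\in\pi^{\tau_M}(M\times M,F_2M)$ be the tautological class of $\tau_M$. Let $\delta_M$ be its image in $\pi^{\tau_M}(M\times M)$.

Let $B=B\mathrm{SCAT}$, and give the universal stable bundle $\gamma$ virtual dimension $d$. Let
$$q\colon E\to B$$
be the fibration $\Omega^\infty S^\gamma$. A map $Y\to E$ consists of a stable oriented bundle $\xi$ of dimension $d$ and a representative of a class in $\pi^\xi(Y)$. A homotopy between two such maps gives a stable isomorphism carrying one class to the other.

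The base $B$ and the fiber $\Omega^\infty\Sigma^\infty S^d$ are simply connected and have finitely generated homotopy groups; for $B$ see [KS, MM]. Therefore $E$ is simply connected and of finite type.

The tautological section is natural for families of bundle maps. So for $M\in\mathcal M$ it defines a natural map of pairs
$$c_M\colon (M\times M,F_2M)\to (E,B),\qquad q\circ c_M=\tau_M\circ p_1,$$
which represents $\bar\delta_M$. Here $B\subset E$ is the zero section, and $\tau_M$ also denotes the stable classifying map.

The orientation of $\gamma$ takes the universal section to a class $U\in H^d(E,B)$. Its pullback $U_M$ is the usual Thom class of the diagonal. Evaluation on this class is a natural operation $C\otimes C\to\mathbb Z[d]$, which we call the *intersection number*.

## 5 The homology of $P$

We define three kinds of operations.

For $S\colon\bar l\to\bar j$, let $\Delta_S\colon C^{\otimes j}\to C^{\otimes l}$ be induced by $S^*$.

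For $u\in H^n(B_d^j)$, let $\kappa_u\colon C^{\otimes j}\to C^{\otimes j}[n]$ be the cap product with $(t^j)^*u$.

For a surjection $R\colon\bar k\to\bar j$, let $s(i)=\min R^{-1}(i)$, and call $R$ *ordered* if $s$ is increasing. Ordered surjections correspond to partitions of $\bar k$. Let $D_R\subset M^k$ be the image of $R^*$. The map $s^*\colon M^k\to M^j$ makes $(M^k,M^k-D_R)$ a bundle of pairs, whose fiber is a product of $k-j$ pairs of the form $(M,M-x)$. It has a natural Thom class $U_R$: take the product, over $i\notin\operatorname{im}s$, of the classes $U_M$ in the coordinates $(sR(i),i)$. Define
$$\mu_R=(s^*)_*(U_R\cap-)\colon C^{\otimes k}\to C^{\otimes j}[d(k-j)].$$
This is the umkehr map of the generalized diagonal $R^*$. For $R\colon\bar2\to\bar1$ it is the intersection pairing.

**Lemma 5.1.** *Restricting the operations $\Delta_S\kappa_u$ to $C_*F_j$ gives an isomorphism*
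$$\bigoplus_{S\colon\bar l\to\bar j}H^*(B_d^j)\to H^*\operatorname{Nat}(C_*F_j,C^{\otimes l}).$$

*Proof.* By Lemma 4.1 and the Yoneda lemma,
$$\operatorname{Nat}(C_*F_j,C^{\otimes l})\simeq C_*\big((\bar j\times\mathbb R^d)^l\big)^{h\Gamma^j}.$$
The components of $(\bar j\times\mathbb R^d)^l$ are contractible, are indexed by the maps $S$, and are preserved by $\Gamma^j$. So the right side is $\bigoplus_SC^*(B_d^j)$. This is a free module over $C^*(B_d^j)=\operatorname{Nat}(C_*F_j,\mathbb Z)$, which acts by cap product. The restriction of $\Delta_S$ is the generator of the summand indexed by $S$. ∎

**Theorem 5.2.** *The assignment $(R,S,u)\mapsto\Delta_S\kappa_u\mu_R$ defines an isomorphism*
$$\bigoplus_{j=0}^k\ \bigoplus_{R}\ \bigoplus_{S}H^{n-d(k-j)}(B_d^j)\xrightarrow{\ \cong\ }H^nP(k,l),$$
*where $R$ runs over the ordered surjections $\bar k\to\bar j$ and $S$ over all maps $\bar l\to\bar j$.*

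*Proof.* Let $O_j\subset M^k$ be the open set of tuples with at least $j$ distinct entries. It is a functor of $M$, with $O_0=M^k$ and $O_{k+1}=\emptyset$. The complement $O_j-O_{j+1}$ is the disjoint union of the closed subsets $D_R\cap O_j$, for $R\colon\bar k\to\bar j$ ordered. The set $(s^*)^{-1}(F_jM)$ is an open neighborhood of $D_R\cap O_j$ in $O_j$. Excision and the Thom isomorphism therefore give a natural equivalence
$$C_*(O_j,O_{j+1})\simeq\bigoplus_RC_*F_j[d(k-j)].\tag{1}$$
The restriction of $\mu_R$ to $C_*O_j$ is the projection to the summand $R$ of (1), followed by the inclusion $F_jM\subset M^j$.

We claim that the summands in the theorem with index at least $j$ map isomorphically, by restriction, to $H^*\operatorname{Nat}(C_*O_j,C^{\otimes l})$. This is clear for $j=k+1$. Assume it for $j+1$. Then restriction from $O_j$ to $O_{j+1}$ is onto in every degree, so there is a short exact sequence
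$$0\to H^*\operatorname{Nat}(C_*(O_j,O_{j+1}),C^{\otimes l})\to H^*\operatorname{Nat}(C_*O_j,C^{\otimes l})\to H^*\operatorname{Nat}(C_*O_{j+1},C^{\otimes l})\to0.$$
By (1) and Lemma 5.1, the summands with index exactly $j$ map isomorphically to the kernel. This proves the claim for $j$. The case $j=0$ is the theorem. ∎

We will need one relation in Section 11.

**Lemma 5.3.** *The operations $(p_i)_*(U_M\cap-)\colon C\otimes C\to C[d]$, for $i=1,2$, are homotopic.*

*Proof.* Both factor through $C_*(M^2,F_2M)\simeq C[d]$. The group $H^0P(1,1)=\mathbb Z$ is generated by the identity, so it is detected by evaluation at $\mathbb R^d$. There $p_1$ and $p_2$ are homotopic. ∎

**Remark 5.4.** By (1) and Lemma 4.1, $C^{\otimes k}$ is built by colimits and shifts from the functors corepresented by $\bar j\times\mathbb R^d$ with $j\le k$. So $P(k,l)$ does not change if $\mathcal M$ is replaced by the full subcategory on these objects. In particular, no information about closed manifolds is built into $P$.

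## 6 A strict model

This section restates Theorem 1.1 in classical terms. It is not used later.

Let $\mathcal M^\delta$ be the ordinary category of $d$-manifolds and embeddings. A *chart* is an embedding $\mathbb R^d\to M$. Let $K(M)$ be the nerve of the category of charts, so that an $n$-simplex is a string of $n+1$ embeddings
$$\mathbb R^d\to\cdots\to\mathbb R^d\to M.$$
The charts whose images contain a given point form a cofiltered category. Hence $K(M)$ is naturally weakly equivalent to $M$, by [Lu, Theorem A.3.1]. Let $\hat CM$ be the unnormalized chain complex of $K(M)$.

Let $P^\delta(k,l)$ be the complex of strictly natural graded homomorphisms $\hat C^{\otimes k}\to\hat C^{\otimes l}$. This is a differential graded prop, and it acts on every $\hat CM$. By a *strict algebra* we mean a complex of free abelian groups with an action of $P^\delta$.

**Lemma 6.1.** *Each $\hat C^{\otimes k}$ is a complex of projective functors on $\mathcal M^\delta$.*

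*Proof.* In each degree it is a sum of copies of $\mathbb Z[\operatorname{Emb}(\mathbb R^d,-)^k]$. Consider manifolds $W$ equipped with $k$ charts that cover $W$. Such an object has no nontrivial automorphisms. Sending a $k$-tuple of charts in $M$ to the union of their images therefore gives a natural bijection
$$\operatorname{Emb}(\mathbb R^d,M)^k\cong\coprod_W\operatorname{Emb}(W,M),$$
where $W$ runs over the isomorphism classes of these objects. Thus our functor is a sum of corepresentable ones. ∎

**Proposition 6.2.** (a) *A strict algebra functorially determines a $P$-algebra with the same underlying complex, and $\hat CM$ determines $A_M$.*

(b) *For CAT $=$ Top, restriction $P(k,l)\to P^\delta(k,l)$ is a quasi-isomorphism.*

*Proof.* (a) A strict algebra extends to a symmetric monoidal dg functor on the category of finite twisted complexes over $P^\delta$, that is, iterated mapping cones of shifts of the $\hat C^{\otimes k}$. Invert the chain homotopy equivalences in this category [Lu, 1.3.4.5 and 4.1.7.4]. By Lemma 6.1, the result is the stable subcategory $\mathcal P^\delta\subset\operatorname{Fun}(\mathcal M^\delta,\mathcal D)$ generated by the $C^{\otimes k}$. We obtain an exact symmetric monoidal functor $\mathcal P^\delta\to\mathcal D$, which for $\hat CM$ is evaluation at $M$. Compose it with the restriction $\mathcal P\to\mathcal P^\delta$.

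(b) Let $\Gamma^\delta$ be $\Gamma$ made discrete. The formula for $F_jM$ in Lemma 4.1 holds with discrete sets of embeddings and $\Gamma^\delta$, again by [Lu, A.3.1]. So the proof of Theorem 5.2 computes $H^*P^\delta(k,l)$, with $B\Gamma^\delta$ in place of $B_d$. In the topological category $B\Gamma^\delta\to B_d$ is a homology equivalence, by theorems of Mather, Thurston and Segal [Th, Se, McD]. ∎

By part (a), Theorem 1.1 implies the following statement for CAT $=$ Top or PL: *$M$ and $N$ are isomorphic if and only if $\hat CM$ and $\hat CN$ are joined by a zigzag of quasi-isomorphisms of strict algebras.*

## 7 From algebras to maps

We use the following theorem of Mandell [Ma, Theorem A]. Write $[-,-]_{E_\infty}$ for maps in the homotopy category of $E_\infty$ algebras over $\mathbb Z$.

**Theorem 7.1.** *There is a function*
$$\epsilon\colon[C^*Y,C^*X]_{E_\infty}\to[X,Y],$$
*natural in spaces $X$ and in finite type nilpotent spaces $Y$, such that $\epsilon(f^*)=f$. If $X$ has finite type, then $\psi$ and $\epsilon(\psi)$ induce the same map on cohomology.*

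We identify $E_\infty$ algebras over $\mathbb Z$ with $E_\infty$ ring spectra under $\mathbb Z$ [RS]. The two resulting cochain functors agree, since each takes colimits of spaces to limits and takes a point to $\mathbb Z$.

**Construction 7.2.** In a symmetric monoidal stable $\infty$-category, the functor $X\mapsto\operatorname{map}(X,\mathbf 1)$ is lax symmetric monoidal. It therefore takes cocommutative coalgebras to $E_\infty$ rings under $\operatorname{map}(\mathbf 1,\mathbf 1)$, naturally for exact symmetric monoidal functors. In $\mathcal D$, $\mathcal F$ and $\mathcal P$ we have $\operatorname{map}(\mathbf 1,\mathbf 1)=\mathbb Z$; for the last two this holds because $\emptyset$ is initial in $\mathcal M$. The space of $E_\infty$ self-maps of $\mathbb Z$ is contractible, so all the maps below are maps of $E_\infty$ algebras over $\mathbb Z$.

The objects $C$ and $C\otimes C$ are cocommutative coalgebras in $\mathcal P$, and $p_1,p_2$ are coalgebra maps. For a $P$-algebra $A$ and $k=1,2$, put
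$$A^{(k)}=A(C^{\otimes k})^\vee .$$
These are $E_\infty$ algebras, with maps $p_1^*,p_2^*\colon A^{(1)}\to A^{(2)}$. The functor $A$ gives compatible $E_\infty$ maps $P(k,0)\to A^{(k)}$.

The natural maps $\tau_M$ and $c_M$ induce coalgebra maps in $\mathcal F$, from $C$ to the constant functor $C_*B$ and from $C\otimes C$ to the constant functor $C_*E$. They therefore induce $E_\infty$ maps $C^*B\to P(1,0)$ and $C^*E\to P(2,0)$. Composing, we obtain
$$\tau_A\colon C^*B\to A^{(1)},\qquad c_A\colon C^*E\to A^{(2)},\qquad c_A\,q^*\simeq p_1^*\,\tau_A .$$

All of this is functorial in $A\in\operatorname{Alg}$. For $A=A_M$ it gives $C^*M$ and $C^*(M\times M)$ with the maps $p_i^*$, $\tau_M^*$ and $c_M^*$, naturally in $M$.

We now treat objects and automorphisms together. Let $M$ be closed. Either let $Z$ be a point and $T=M$, or let $Z$ be the circle and $T$ the mapping torus of an automorphism of $M$. In both cases the bundle $p\colon T\to Z$ defines a functor $Z\to\mathcal M$, and hence a map $Z\to\operatorname{Alg}$. Taking the colimit over $Z$ of the maps $c_M$ gives
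$$c_{T/Z}\colon T\times_ZT\to E.$$
The space $T\times_ZT$ is the total space of the vertical tangent bundle $\tau^v$. The map $c_{T/Z}$ represents the image $\delta_{T/Z}\in\pi^{\tau^v}(T\times_ZT)$ of the tautological class of $\tau^v$.

**Proposition 7.3.** *Let $N$ be a closed simply connected $d$-manifold. Suppose given a homotopy from $Z\to\operatorname{Alg}$ to the constant map at $A_N$. Let $\phi\colon C^*N\to C^*M$ be the $E_\infty$ map it induces at the base point. Then there is a map $g\colon T\to N$ such that $g|_M\simeq\epsilon(\phi)$ and*
$$c_N\circ(g\times g)\simeq c_{T/Z}\colon T\times_ZT\to E.\tag{2}$$

*Proof.* Apply Construction 7.2 to the homotopy and take limits over $Z$. The limits of the families $C^*M$ and $C^*(M\times M)$ are $C^*T$ and $C^*(T\times_ZT)$. We obtain $E_\infty$ maps
$$\psi_1\colon C^*N\to C^*T,\qquad\psi_2\colon C^*(N\times N)\to C^*(T\times_ZT).$$
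In the homotopy category, $\psi_1$ restricts to $\phi$ on the fiber, and
$$\psi_2\,p_i^*=p_i^*\,\psi_1\quad(i=1,2),\qquad\psi_2\,c_N^*=c_{T/Z}^*.$$

Put $g=\epsilon(\psi_1)$. The spaces $N$, $N\times N$ and $E$ are simply connected and of finite type, so the naturality in Theorem 7.1 applies. It gives $g|_M=\epsilon(\phi)$ and
$$p_i\circ\epsilon(\psi_2)=\epsilon(\psi_2\,p_i^*)=\epsilon(p_i^*\,\psi_1)=g\circ p_i .$$
Hence $\epsilon(\psi_2)=g\times g$. Finally,
$$c_N\circ\epsilon(\psi_2)=\epsilon(\psi_2\,c_N^*)=\epsilon(c_{T/Z}^*)=c_{T/Z}.\qquad∎$$

## 8 The main theorems

**Definition 8.1.** A map $f\colon T\to T'$ between closed manifolds of the same dimension *preserves the diagonal* if there is a stable CAT isomorphism $b\colon\tau_T\to f^*\tau_{T'}$ such that $b_*\delta_T=(f\times f)^*\delta_{T'}$.

The next two results are proved in Sections 9 and 10.

**Proposition 8.2.** *If $g\colon T\to N$ satisfies* (2), *then $(g,p)\colon T\to N\times Z$ preserves the diagonal.*

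**Proposition 8.3.** *A homotopy equivalence of closed oriented manifolds that preserves the diagonal has trivial normal invariant.*

We recall what is needed from surgery theory [Br, Wa, KS, MM]. A *normal invariant* of an $n$-dimensional Poincaré complex $X$ is an isomorphism class of pairs $(\nu,\rho)$. Here $\nu$ is a stable CAT bundle of dimension $-n$, and $\rho\in\pi_0(X^\nu)$ maps to a fundamental class under the Hurewicz map and the Thom isomorphism.

A closed manifold $T$ has the normal invariant $(\nu_T,\rho_T)$ given by its normal bundle and collapse map. A homotopy equivalence $T\to T'$ has *trivial normal invariant* if it is covered by a stable bundle map $\nu_T\to\nu_{T'}$ taking $\rho_T$ to $\rho_{T'}$. For a compact manifold $X$, the normal invariants relative to the boundary are identified with $[X/\partial X,G/\mathrm{CAT}]$.

**(S1)** In Top or PL, let $f$ be a homotopy equivalence of compact simply connected manifolds of dimension $n\ge5$ that is an isomorphism on the boundary. If its normal invariant is trivial, then $f$ is homotopic rel boundary to an isomorphism. This also holds for closed topological $4$-manifolds [FQ, Section 11.3]. For closed smooth manifolds with $n\geq5$, it holds after taking the connected sum of the source with a sphere in $bP_{n+1}$. The latter group vanishes for $n$ even [KM].

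**(S2)** In Top or PL, a simply connected finite Poincaré complex of dimension at least five that has a normal invariant is homotopy equivalent to a closed manifold.

**(S3)** In Top or PL, concordant automorphisms of a closed simply connected manifold of dimension at least six are isotopic. This is Cerf's theorem [Ce] in these categories; see [BLR] and its appendix by Pedersen.

*Proof of Theorem 1.1.* An isomorphism induces a quasi-isomorphism. Conversely, given a quasi-isomorphism $A_M\to A_N$, apply Proposition 7.3 with $Z$ a point. We get $f=\epsilon(\phi)\colon M\to N$ with $c_N\circ(f\times f)\simeq c_M$.

By Theorem 7.1, $f$ induces the same map as $\phi$ on cohomology. So $f$ is a homotopy equivalence. We have $(f\times f)^*U_N=U_M$ in $H^d(M\times M)$, and restricting this to $\{x\}\times M$ shows that $f$ preserves orientations. By Propositions 8.2 and 8.3 its normal invariant is trivial. Now apply (S1). ∎

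*Proof of Theorem 1.3.* Isotopic isomorphisms induce homotopic maps. For the converse it suffices to consider an automorphism $h$ of $M$ whose induced map is homotopic to the identity of $A_M$.

Let $T$ be the mapping torus of $h$. The loop $S^1\to\operatorname{Alg}$ is null-homotopic relative to the base point. Proposition 7.3 gives $g\colon T\to M$ satisfying (2), with $g|_M\simeq\epsilon(\mathrm{id})=\mathrm{id}$. After a homotopy of $g$ we may assume $g|_M=\mathrm{id}$. Then $(g,p)\colon T\to M\times S^1$ is a homotopy equivalence. By Propositions 8.2 and 8.3 its normal invariant is trivial.

Cutting along $M$ gives a homotopy equivalence $H\colon M\times I\to M\times I$ that is the identity at one end and $h$ at the other. Its relative normal invariant maps to the normal invariant of $(g,p)$ under
$$[(M\times S^1)/M,\,G/\mathrm{CAT}]\to[M\times S^1,\,G/\mathrm{CAT}].$$
This map is injective, because $M$ is a retract of $M\times S^1$ and $G/\mathrm{CAT}$ is an infinite loop space. So $H$ has trivial normal invariant. By (S1) it is homotopic rel boundary to an isomorphism, which is a concordance from the identity to $h$. Now apply (S3). ∎

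## 9 Proof of Proposition 8.2

Put $Y=T\times_ZT$, and let $\Delta\colon T\to Y$ be the diagonal. The homotopy (2) gives a bundle isomorphism over $Y$, whereas we need one over $T$. The following lemma supplies it, using the fact that $\delta_{T/Z}$ is supported on the diagonal.

**Lemma 9.1.** *There is a stable isomorphism $b\colon\tau^v\to g^*\tau_N$ over $T$ such that*
$$b_*\delta_{T/Z}=\big((g\times g)^*\delta_N\big)\big|_Y .$$

*Proof.* By (2) there is a stable isomorphism $\tilde b\colon p_1^*\tau^v\to p_1^*g^*\tau_N$ over $Y$ that takes $\delta_{T/Z}$ to the right-hand side. Let $b=\Delta^*\tilde b$.

The automorphism $(p_1^*b)^{-1}\tilde b$ acts on the parametrized sphere spectrum $S^{p_1^*\tau^v}$ as multiplication by a unit $u\in\pi^0(Y)$, and $\Delta^*u=1$. Since $Y$ is an ANR, the diagonal has an open neighborhood $O$ whose inclusion into $Y$ is homotopic to $\Delta p_1$. Hence $u|_O=1$.

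By excision, $u$ acts as the identity on
$$\pi^{\tau^v}(Y,Y-\Delta T)\cong\pi^{\tau^v}(O,O-\Delta T).$$
The class $\delta_{T/Z}$ comes from this group, so $u\,\delta_{T/Z}=\delta_{T/Z}$. Thus $b$ and $\tilde b$ have the same effect on it. ∎

This proves the proposition when $Z$ is a point. Now let $Z=\mathbb R/\mathbb Z$, and let $\theta_s$ be the suspension flow on the mapping torus. The map
$$e\colon Y\times(-\tfrac14,\tfrac14)\to T\times T,\qquad e(x,y,s)=(x,\theta_sy),$$
is a CAT isomorphism onto a neighborhood of $Y$, and it commutes with $p_1$. It therefore identifies $\tau_T$ with $\tau^v\oplus\mathbb R$. For any stable bundle $\xi$ over $T$, suspension and excision along $e$ give a homomorphism
$$J\colon\pi^\xi(Y)\cong\pi^{\xi+1}(T\times T,\,T\times T-Y)\to\pi^{\xi+1}(T\times T).$$
It has three properties.

(i) $J$ commutes with isomorphisms of bundles over $T$.

(ii) $J(\delta_{T/Z})=\delta_T$, since tautological classes are multiplicative.

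(iii) For $a\in\pi^\xi(T\times T)$ we have $J(a|_Y)=a\cdot(p\times p)^*\delta_Z$. Indeed, $e^*a$ is pulled back from $a|_Y$ by homotopy invariance, and $e^*(p\times p)^*\bar\delta_Z$ is the suspension class.

Since $\delta_{N\times Z}$ is the product of $\delta_N$ and $\delta_Z$, its pullback along $(g,p)\times(g,p)$ is
$$(g\times g)^*\delta_N\cdot(p\times p)^*\delta_Z=J(b_*\delta_{T/Z})=(b\oplus1)_*\delta_T .$$
The first equality uses (iii) and Lemma 9.1, and the second uses (i) and (ii). ∎

## 10 Proof of Proposition 8.3

Let $X$ have the homotopy type of a finite complex, and let $D(X_+)$ be the Spanier–Whitehead dual of $X_+$. A class $\delta\in\pi^\xi(X\times X)$ is the same as a stable map $X^{-\xi}\wedge X_+\to S^0$. It has an adjoint
$$\delta^\sharp\colon X^{-\xi}\to D(X_+).$$
If $\xi$ is oriented of dimension $n$, then under the Thom isomorphism $\delta^\sharp$ induces on homology the slant product $H_i(X)\to H^{n-i}(X)$ with the image of $\delta$ in $H^n(X\times X)$.

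We need Atiyah duality [At] in the following form. We include a proof because the identification in part (b) must be an isomorphism of CAT bundles, and not just of spherical fibrations.

**Lemma 10.1.** *Let $T$ be a closed oriented manifold.*

(a) *$\delta_T^\sharp$ is an equivalence.*

(b) *There is a stable CAT isomorphism $\nu_T\cong-\tau_T$ under which $\delta_T^\sharp(\rho_T)=1\in\pi^0(T)$.*

*Proof.* (a) Slant product with the class of the diagonal is the Poincaré duality isomorphism [Sp, Section 6.2], and both spectra are bounded below.

(b) Normal microbundles exist, and are unique up to isotopy, after the ambient manifold is multiplied by a Euclidean space [Mi], [Hi], [KS, Essay IV]. Choose $T\subset\mathbb R^m$ with a normal microbundle $r\colon W\to T$, where $W$ is open in $\mathbb R^m$. Its Thom space is the homotopy cofiber of $W-T\to W$. If $D^m$ is a large ball centered at $0$, the collapse map is
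$$(\mathbb R^m,\mathbb R^m-D^m)\to(\mathbb R^m,\mathbb R^m-T),$$
followed by excision.

The diagonal $\Delta T\subset W\times T$ has two normal microbundles. The first has projection $(w,y)\mapsto r(w)$, and it is the Whitney sum of $W\to T$ and $\tau_T$. The second has projection $(w,y)\mapsto y$, and it is trivialized by
$$\beta'(w,y)=w-y.$$
After increasing $m$, there is an isotopy $h_t$ of a neighborhood of $\Delta T$, fixed on $\Delta T$, such that $h_0$ is the inclusion and $h_1$ carries the first microbundle to the second. Then $\beta=\beta'h_1$ is a CAT trivialization of the first microbundle. We use it to identify $\nu_T$ with $-\tau_T$.

With this identification, the pairing adjoint to $\delta_T^\sharp$ is represented by
$$(W,W-T)\times T\subset(W\times T,\,W\times T-\Delta T)\xrightarrow{\ \beta\ }(\mathbb R^m,\mathbb R^m-0).$$
Here $\beta$ is defined only near $\Delta T$, which suffices by excision. The isotopy allows us to replace $\beta$ by $\beta'$. So $\delta_T^\sharp(\rho_T)$ is represented by
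$$(\mathbb R^m,\mathbb R^m-D^m)\times T\to(\mathbb R^m,\mathbb R^m-0),\qquad(w,y)\mapsto w-y .$$
The homotopy $w-ty$ shows that this class is $1$. ∎

*Proof of Proposition 8.3.* Let $f\colon T\to T'$ and $b$ be as in Definition 8.1. Identify the normal bundles with the negatives of the tangent bundles by Lemma 10.1(b). Then $b$ gives a stable CAT bundle map $\nu_T\to\nu_{T'}$ over $f$. Let $f_b$ be the induced map of Thom spectra. The equation $b_*\delta_T=(f\times f)^*\delta_{T'}$ says that
$$\delta_T^\sharp=D(f)\circ\delta_{T'}^\sharp\circ f_b .$$
Therefore
$$D(f)\,\delta_{T'}^\sharp(f_b\rho_T)=1=D(f)\,\delta_{T'}^\sharp(\rho_{T'}).$$
Both $D(f)$ and $\delta_{T'}^\sharp$ are equivalences, so $f_b\rho_T=\rho_{T'}$. ∎

## 11 Proof of Theorem 1.4

If $X$ is homotopy equivalent to a closed $d$-manifold $M$, then $A_M$ is nondegenerate by Poincaré duality.

Conversely, let $A$ be nondegenerate, with underlying complex $V$, and suppose $A^{(1)}\simeq C^*X$. Then $V\simeq V^\vee[d]$ is a perfect complex, so $V\simeq C_*X$. It also follows that the $E_\infty$ map $A^{(1)}\otimes A^{(1)}\to A^{(2)}$ given by $p_1^*$ and $p_2^*$ is an equivalence. Thus $A^{(2)}\simeq C^*(X\times X)$, compatibly with the projections.

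Define
$$\xi=\epsilon(\tau_A)\colon X\to B,\qquad c=\epsilon(c_A)\colon X\times X\to E.$$
Naturality of $\epsilon$ gives $qc\simeq\xi p_1$. A choice of such a homotopy makes $c$ into a class $\delta\in\pi^\xi(X\times X)$, whose image in cohomology is $U_X=c^*U$.

By the last sentence of Theorem 7.1, $U_X=c_A(U)$, which is the intersection number of $A$. Nondegeneracy therefore says that the slant product
$$\sigma\colon H_i(X)\to H^{d-i}(X)$$
with $U_X$ is an isomorphism. Hence $\delta^\sharp\colon X^{-\xi}\to D(X_+)$ is an equivalence. Let $\rho\in\pi_0(X^{-\xi})$ be the preimage of $1$, and let $[X]\in H_d(X)$ be its Hurewicz image. Then $\sigma[X]=1$.

Apply $A$ to Lemma 5.3 and dualize. This gives
$$p_1^*a\cup U_X=p_2^*a\cup U_X\qquad\text{for all }a\in H^*(X).$$
Taking the slant product with $[X]$ yields
$$\sigma(a\cap[X])=\pm\,a\cup\sigma[X]=\pm a .$$
So cap product with $[X]$ is an isomorphism. Thus $X$ is a Poincaré complex of dimension $d$, and $(-\xi,\rho)$ is a normal invariant. The theorem follows from (S2). ∎

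## 12 Parallelizable manifolds

Let $\mathcal M^{\mathrm{fr}}$ be the $\infty$-category of smooth framed $d$-manifolds, that is, manifolds with a null-homotopy of $t$ [AF]. Define $P^{\mathrm{fr}}$, $\mathcal P^{\mathrm{fr}}$ and $P^{\mathrm{fr}}$-algebras as in Section 3.

**Corollary 12.1.** (a) *$H^*P^{\mathrm{fr}}(k,l)$ is free abelian, with basis the operations $\Delta_S\mu_R$.*

(b) *Closed simply connected framed manifolds of dimension $d\ge5$ with quasi-isomorphic $P^{\mathrm{fr}}$-algebras are homeomorphic.*

*Proof.* In $\mathcal M^{\mathrm{fr}}$, Lemma 4.1 holds with a contractible monoid in place of $\Gamma$. So the proof of Theorem 5.2 applies with a point in place of $B_d$, which gives (a). For (b), forgetting framings gives an exact symmetric monoidal functor $\mathcal P\to\mathcal P^{\mathrm{fr}}$ that commutes with evaluation. Now apply Theorem 1.1(b). ∎

Thus the homology of $P^{\mathrm{fr}}$ is generated by the intersection pairing, the diagonal and the augmentation alone. The next example shows that its algebras are nevertheless not homotopy invariants. Examples of this kind are classical; compare [MTW].

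**Example 12.2.** Let $K\to S^6$ be the degree one normal map of Kervaire invariant one, where $K=S^3\times S^3$ has its Lie framing. Multiply by $S^3$. Since $L_9(\mathbb Z)=0$, surgery gives a homotopy equivalence
$$f\colon N\to S^3\times S^6$$
with $N$ smooth and stably parallelizable. The manifold $N$ has the same mod 2 semicharacteristic as $S^3\times S^6$, so it is parallelizable [BK]. The topological normal invariant of $f$ restricts on $S^6$ to the nonzero element of $\pi_6(G/\mathrm{Top})=\mathbb Z/2$. This element is the surgery obstruction of the transverse preimage of $S^6$.

If $N$ were homeomorphic to $S^3\times S^6$, some self-equivalence $h$ of $S^3\times S^6$ would have the same nonzero invariant. Precompose $h$ with a reflection, if necessary, and with a diffeomorphism $(x,y)\mapsto(x\alpha(y),y)$ for a suitable $\alpha\colon S^6\to S^3$. We may then assume that $p_1h$ is homotopic to $p_1$ on $S^3\vee S^6$. So $p_1h$ is homotopic to $p_1$ altered in a small ball by an element of $\pi_9(S^3)=\mathbb Z/3$.

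The preimage of $S^6$ is now the disjoint union of $S^6$ and a framed manifold representing this element. The element stabilizes to zero in $\pi_6^s=\mathbb Z/2$, so the surgery obstruction vanishes, a contradiction.

Hence $N$ and $S^3\times S^6$ are not homeomorphic. They have equivalent $E_\infty$ cochain algebras, matching fundamental classes and trivial tangent bundles. By Theorem 1.1 and Corollary 12.1, their chain complexes are not quasi-isomorphic as $P$-algebras, nor as $P^{\mathrm{fr}}$-algebras for any choice of framings.
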